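# Backtracking, bottlenecks and visibility for Weil–Petersson geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Weil–Petersson geodesics do not backtrack in the curve graph of any non-annular subsurface. We deduce a necessary and sufficient condition for two arbitrary geodesic rays to have a bottleneck in Teichmüller space, or equivalently to be joined by a geodesic line there. We also disprove the conjecture of Minsky and Modami on bottlenecks for the strata of filling multicurves, and prove corrected versions of it.

## 1. Introduction

In this paper we determine which pairs of Weil–Petersson (WP) rays are joined by a geodesic line in Teichmüller space, and which pairs of completion strata force the geodesics between them through a bounded region. Both questions were studied by Minsky and Modami [MiM]. Our answers rest on Theorem 1.4, which controls the subsurface projections of every WP geodesic.

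Throughout, $S$ is a surface of genus $g$ with $p$ punctures and complexity $\xi(S)=3g-3+p\ge1$. We write $\mathcal T$ for the WP completion of $\mathrm{Teich}(S)$ and $\mathcal S(\sigma)$ for the stratum of a multicurve $\sigma$. A *domain* is a connected essential subsurface of positive complexity, possibly $S$ itself. A multicurve *cuts* a domain if it cannot be isotoped off it.

### Bottlenecks and visibility

A *bottleneck* for two subsets of $\mathcal T$ is a compact set meeting every geodesic segment from one to the other. Conjecture 1.1 of [MiM] asserts that $\mathcal S(\omega)$ and $\mathcal S(\omega')$ have a bottleneck whenever $\omega$ and $\omega'$ fill $S$.

The main theorem of [MiM], Theorem 1.2 there, gives a bottleneck for two rays under additional hypotheses. The rays must be strongly asymptotic to the thick parts of these strata. The multicurves must be *co-large*, meaning that each bounds a subsurface whose complement consists of annuli and pairs of pants.

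We treat all pairs of rays. By Proposition 4.1, an infinite ray is asymptotic to a product of rays in the completed Teichmüller spaces of disjoint domains $Y_1,\dots,Y_k$, its *supports*. The $i$-th factor has a speed $w_i>0$, with $\sum w_i^2=1$, and an ending lamination $\lambda_i$ filling $Y_i$.

**Theorem 1.1.** *Let $r,r'$ be infinite geodesic rays in $\mathcal T$, with data $(Y_i,\lambda_i,w_i)$ and $(Y'_j,\lambda'_j,w'_j)$. The following are equivalent.*

1. *Some compact subset of $\mathrm{Teich}(S)$ meets $\overline{r(s)r'(t)}$ for all sufficiently large $s,t$.*
2. *Some bi-infinite geodesic in $\mathrm{Teich}(S)$ is asymptotic to $r$ in one direction and to $r'$ in the other.*
3. *The following three conditions hold.*
   - *(a) Every curve cuts some $Y_i$ or some $Y'_j$.*
   - *(b) The laminations $\bigcup\lambda_i$ and $\bigcup\lambda'_j$ are distinct.*
   - *(c) If $I,J$ are nonempty and $Y_i$ is disjoint from $Y'_j$ for all $i\in I$, $j\in J$, then*
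$$\sum_{i\in I}w_i^2+\sum_{j\in J}w_j'^2<1 .$$

Adding initial segments of the rays to the set in (1) gives a bottleneck. The theorem contains Theorem 1.2 of [MiM] (see §4.4). It also shows that **any two rays with distinct minimal filling ending laminations have a bottleneck and are joined by a line**, with no assumption of recurrence or bounded combinatorics. In general the speeds matter, and not only the laminations (Example 5.1).

We turn to strata. Say that a set *blocks* $\omega$ and $\omega'$ if it meets every geodesic segment from $\mathcal S(\omega)$ to $\mathcal S(\omega')$. The conjecture fails even if "compact" is weakened to "bounded".

**Theorem 1.2.** *If $\xi(S)\ge4$, there are two curves that fill $S$ and are not blocked by any bounded set. If $\xi(S)\le3$, any two filling multicurves are blocked by a bounded set.*

To state what is true, let $\omega$ be a nonempty multicurve and define:

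- $\mathcal D(\omega)$, the set of domains not cut by $\omega$;
- $\mathcal A(\omega)$, the set of curves disjoint from $\omega$ that are not components of it;
- $\mathcal B(\omega)$, the union of $\omega$, $\mathcal A(\omega)$, and the set of curves that fail to cut some domain of $\mathcal D(\omega)$.

**Theorem 1.3.** *Let $\omega,\omega'$ be nonempty multicurves.*

1. *They are blocked by a bounded set if and only if no domain of $\mathcal D(\omega)$ is equal to, or disjoint from, a domain of $\mathcal D(\omega')$.*
2. *They are blocked by a bounded subset of some thick part of $\mathrm{Teich}(S)$ if and only if $\mathcal B(\omega)\cap\mathcal B(\omega')=\emptyset$.*
3. *If $\mathcal B(\omega)\cap\mathcal B(\omega')=\emptyset$, and every curve of $\mathcal A(\omega)$ crosses every curve of $\mathcal A(\omega')$, then they are blocked by a compact subset of $\mathrm{Teich}(S)$.*

Suppose that some component of $\omega$ is at distance at least $4$ from some component of $\omega'$ in the curve graph. Then the crossing condition in (3) is automatic, so the condition in (2) characterizes bottlenecks in $\mathrm{Teich}(S)$. At distance at least $5$ that condition always holds, and at distance $4$ it can fail (Example 5.2). For the remaining pairs, which satisfy (2) but not the crossing condition, we do not decide whether the blocking set can be taken compact.

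### Itinerary and subsurface projections

Let $\pi_Y$ be the projection to the curve graph $\mathcal C(Y)$. Write $d_Y(x,y)$ for the distance from $\pi_Y(x)$ to $\pi_Y(y)$, and $[x,y]_Y$ for a geodesic between them.

**Theorem 1.4.** *There is $D=D(S)$ such that for all $x,y\in\mathcal T$, all $z\in\overline{xy}$ and all domains $Y$, the point $\pi_Y(z)$ is within $D$ of $[x,y]_Y$. Moreover, if $Y\neq S$ and $d_Y(x,y)\ge D$, then $\overline{xy}$ passes within $D$ of $\mathcal S(\partial Y)$.*

Thus WP geodesics project to uniform unparametrized quasi-geodesics in every $\mathcal C(Y)$; in current terminology, they are hierarchy paths. We make no such claim for annuli.

### Brief historical sketch

Brock, Masur and Minsky introduced WP ending laminations and proved visibility for recurrent rays [BMM1]. Comparisons between WP geodesics and hierarchies were known in low complexity [BrM], under bounded combinatorics [BMM2], and for narrow end invariants [Mod]. The analogue of Theorem 1.4 for Teichmüller geodesics is due to Rafi [R]; for the Thurston metric see [LMRT].

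Condition (c) is the strict form of the condition of Owen and Provan [OP] for a geodesic in tree space to pass through the cone point. Our compactness arguments follow the pattern of [MiM, §4] and use the length and twisting estimates of [Mod, MiM].

### Plan of the paper

Section 2 collects the known results that we use. Section 3 proves Theorem 1.4. Section 4 treats rays, and Section 5 treats strata.

## 2. Background

We fix a nonprincipal ultrafilter on $\mathbb N$. In arguments about sequences, limits are taken along it and assertions are made for almost every $n$.

### 2.1. Curves and surfaces

Two domains are nested, are disjoint, or *overlap*. The multicurve $\partial W$ cuts $Y$ exactly when $W\subsetneq Y$ or $W$ overlaps $Y$.

The *factors* of a multicurve $\sigma$ are the components of $S\smallsetminus\sigma$ of positive complexity. A domain is not cut by $\sigma$ exactly when it is nested in a factor. The complexities of disjoint proper subdomains of $Y$ sum to less than $\xi(Y)$.

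### 2.2. Weil–Petersson geometry

For the following facts see [W, DW] and [MiM, §2].

The space $\mathcal T$ is complete and CAT(0), and $\mathrm{Teich}(S)$ is a Riemannian manifold of negative curvature. The closure $\mathcal T_\sigma$ of $\mathcal S(\sigma)$ is convex. It is isometric to the product of the completed Teichmüller spaces $\mathcal T(Y)$ of the factors of $\sigma$. Hence
$$\varphi_\sigma=d(\,\cdot\,,\mathcal T_\sigma)$$
is a convex function.

For curves $\alpha_n$ and points $x_n$, we have $\varphi_{\alpha_n}(x_n)\to0$ if and only if $\ell_{\alpha_n}(x_n)\to0$. There is $c_0>0$ such that $d(\mathcal T_\alpha,\mathcal T_{\alpha'})\ge c_0$ whenever $\alpha$ crosses $\alpha'$. The interior of a segment from $\mathcal S(\sigma)$ to $\mathcal S(\tau)$ lies in $\mathcal S(\sigma\cap\tau)$ (*non-refraction*).

**Lemma 2.1.** *Let $x_n$ lie in a fixed thick part of $\mathrm{Teich}(S)$, and let $(\mathcal T^*,x)$ be the ultralimit of $(\mathcal T,x_n)$. Let $\zeta$ be a segment, ray or line through $x$, and let $C\subset\mathcal T^*$ be closed and convex. If $d(\cdot,C)$ is bounded on $\zeta$ and vanishes at each endpoint of $\zeta$, then $\zeta\subset C$.*

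*Proof.* For segments and rays this follows from convexity. On a line the distance is constant, and if it is positive then $\zeta$ bounds a flat strip [BH, II.2.12–13]. But the mapping class group acts cocompactly on the thick part, so a neighborhood of $x$ is isometric to a ball in $\mathrm{Teich}(S)$. Such a ball is negatively curved. ∎

### 2.3. Coarse geometric models

For $x\in\mathcal T$, let $\pi_Y(x)$ be a vertex in the projection of a Bers pants decomposition of $x$. Such a decomposition contains all sufficiently short curves. Write $\{a\}_A=a$ if $a\ge A$, and $\{a\}_A=0$ otherwise.

There are constants $E,A_0$, depending only on $S$, with the following properties. Brock's quasi-isometry [Br] transfers the statements from the pants graph to $\mathcal T$.

**(C1)** [MaM1, MaM2] The graphs $\mathcal C(Y)$ are uniformly hyperbolic, and the maps $\pi_Y$ are uniformly coarsely Lipschitz. Disjoint multicurves that cut $Y$ have projections within $E$ of each other. If $\sigma$ cuts $Y$ and $x\in\mathcal T_\sigma$, then $d_Y(x,\sigma)\le E$.

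**(C2)** [MaM2] For each $A\ge A_0$, the distance $d(x,y)$ and the sum $\sum_W\{d_W(x,y)\}_A$ over all domains agree up to multiplicative and additive constants depending on $A$ and $S$.

**(C3)** [MaM2, BKMM] If $\partial W$ cuts $Y$ and $d_W(x,y)>E$, then $[x,y]_Y$ passes within $E$ of $\pi_Y(\partial W)$. If moreover $W\subsetneq Y$, then some vertex of $[x,y]_Y$ does not cut $W$.

**(C4)** [Beh] If $W$ and $Y$ overlap, then $\min\{d_Y(x,\partial W),d_W(x,\partial Y)\}\le E$. Here $x$ is a point, or a curve cutting both domains.

**(C5)** [BKMM] There are uniformly coarsely Lipschitz maps $p_Y:\mathcal T\to\mathcal T(Y)$ with $d_W(x,p_Y(x))\le E$ for $W\subseteq Y$. When $Y$ is a factor of $\sigma$, the map $p_Y$ coarsely agrees on $\mathcal T_\sigma$ with the $Y$-coordinate. The point $x_\sigma\in\mathcal T_\sigma$ with coordinates $p_Y(x)$ satisfies $d_W(x,x_\sigma)\le E$ for all $W$ not cut by $\sigma$.

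**(C6)** [BM, Theorem 3.2] There is a coarsely Lipschitz map $\mu:\mathcal T^3\to\mathcal T$ such that, for every $W$, the point $\pi_W(\mu(x,z,y))$ is within $E$ of each of $[x,z]_W$, $[z,y]_W$ and $[x,y]_W$.

By (C1), (C2) and (C5), a bound on $\varphi_\sigma(x)$ is equivalent to a bound on $d_W(x,\sigma)$ over all $W$ cut by $\sigma$.

We identify $\partial\mathcal C(Y)$ with the space of minimal filling laminations of $Y$ [K].

### 2.4. Length-function control

For $x,y\in\mathrm{Teich}(S)$, let $d_\alpha(x,y)$ be the annular coefficient of their Bers markings. For fixed $x,y$ it is bounded independently of $\alpha$.

Let $\zeta_n$ be geodesic segments of bounded length in $\mathrm{Teich}(S)$, and let $\alpha_n$ be curves.

**(L1)** If $\ell_{\alpha_n}$ is bounded below on $\zeta_n$, then the $\alpha_n$-coefficient of the endpoints is bounded.

**(L2)** If that coefficient is bounded, and $\ell_{\alpha_n}$ is bounded below at both endpoints, then $\ell_{\alpha_n}$ is bounded below on $\zeta_n$.

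**(L3)** If $\ell_{\alpha_n}\to0$ uniformly on subsegments of a fixed positive length, then $\ell_{\alpha_n}\to0$ uniformly on $\zeta_n$.

These are Theorem 2.11, Theorem 2.13, and finitely many applications of Lemma 2.10 in [MiM]; see also [Mod, §4].

Fix $o\in\mathrm{Teich}(S)$. Let $\gamma_n$ be unit speed geodesics with interiors in $\mathrm{Teich}(S)$ and with $d(o,\gamma_n(0))$ bounded. A *time* is a bounded sequence $t_n$ of interior parameters. We say that a sequence of curves $\alpha_n$

- *pinches* at $t_n$ if $\ell_{\alpha_n}(\gamma_n(t_n))\to0$;
- is *anchored* at $t_n$ if it does not pinch there and $d_{\alpha_n}(o,\gamma_n(t_n))$ is bounded;
- *lingers on the left* if $\varphi_{\alpha_n}\circ\gamma_n$ is uniformly bounded on intervals $[-L_n,0]$ with $L_n\to\infty$. Lingering on the right is defined in the same way.

**Lemma 2.2.**

1. *If $\alpha_n$ is anchored at $s_n$ and does not pinch between $s_n$ and $t_n$, endpoints included, then it is anchored at $t_n$.*
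2. *If $\alpha_n$ is anchored at two times, then it does not pinch between them.*
3. *If $\alpha_n$ is anchored at some time, then it cannot both pinch and linger. Nor can it pinch at two times with different limits.*
4. *If every sequence of curves is anchored at $t_n$, then $\gamma_n(t_n)$ lies in a fixed compact subset of $\mathrm{Teich}(S)$.*

*Proof.* Parts (1) and (2) are (L1) and (L2). In either situation of (3), convexity gives $\varphi_{\alpha_n}\to0$ on an interval of fixed positive length, which contradicts (L3).

For (4), apply the hypothesis to the shortest curve and to the curve with the largest coefficient. The points $\gamma_n(t_n)$ are then uniformly thick, and all their coefficients relative to $o$ are bounded. By the distance formula for markings [MaM2], their Bers markings lie in a finite set. ∎

## 3. No backtracking

Put $\beta(x,z,y)=d(z,\mu(x,z,y))$. The main result of this section is the following.

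**Theorem 3.1.** *There is a constant, depending only on $S$, that bounds $\beta(x,z,y)$ whenever $z\in\overline{xy}$.*

By (C1) and (C6), this gives the first assertion of Theorem 1.4. The second assertion then follows from the next lemma. In this section, $O(1)$ depends only on $S$.

**Lemma 3.2.** *There is $A_1$ such that if $Y\ne S$ and $d_Y(x,y)\ge A_1$, then some $z\in\overline{xy}$ satisfies $\varphi_{\partial Y}(z)\le\beta(x,z,y)+A_1$.*

*Proof.* As $z$ runs from $x$ to $y$, the point $\pi_Y(\mu(x,z,y))$ moves with bounded jumps from near $\pi_Y(x)$ to near $\pi_Y(y)$. So for some $z$, the point $u=\mu(x,z,y)$ has $d_Y(x,u)>E$ and $d_Y(u,y)>E$.

Let $W$ be cut by $\partial Y$. By (C3), $\pi_W(\partial Y)$ is close to both $[x,u]_W$ and $[u,y]_W$. Since $\pi_W(u)$ is close to $[x,y]_W$, this forces $d_W(u,\partial Y)=O(1)$. Hence $\varphi_{\partial Y}(u)=O(1)$. ∎

We prove Theorem 3.1 by induction on $\xi(S)$. The inductive hypothesis, which is vacuous for $\xi(S)=1$, enters only through the following lemma.

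**Lemma 3.3.** *Let $C$ be a point, or $C=\mathcal T_\sigma$ with $\sigma\neq\emptyset$. For $z\in\overline{xy}$,*
$$\beta(x,z,y)=O\big(1+d(x,C)+d(y,C)\big).$$

*Proof.* Let $x',y'$ be the points of $C$ nearest to $x,y$. Some $z'\in\overline{x'y'}$ is within $\max\{d(x,C),d(y,C)\}$ of $z$. Since $\mu$ is coarsely Lipschitz, it suffices to bound $\beta(x',z',y')$. This is immediate if $C$ is a point.

Otherwise, each coordinate of $z'$ lies on the geodesic between the corresponding coordinates of $x'$ and $y'$. By induction, $\pi_W(z')$ is close to $[x',y']_W$ when $\sigma$ does not cut $W$. By (C1), the same holds when $\sigma$ cuts $W$. Thus $d_W(z',\mu(x',z',y'))=O(1)$ for all $W$, and (C2) applies. ∎

### 3.1. Bad intervals

For a geodesic segment $\gamma$ and a compact parameter interval $J$, set
$$\beta(J)=\sup\{\beta(\gamma(s),\gamma(u),\gamma(t)):\ s\le u\le t\text{ in }J\}.$$
Note that $\beta(J)=O(1+|J|)$.

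Suppose that Theorem 3.1 fails. Then there are segments $\gamma_n$ for which this supremum, taken over the whole segment, is $R_n\to\infty$. All objects below are sequences, and we omit the index $n$.

A nonnegative quantity $f$ is $o(R)$, is $O(R)$, or is *macroscopic* according as $\lim f/R$ is zero, is finite, or is nonzero (possibly infinite). An interval $J$ is *bad* if $\beta(J)$ is macroscopic. The whole parameter interval is bad, and every interval has $\beta(J)\le R$.

We will show that each bad interval contains many disjoint bad intervals. We then use them to confine the motion of $\gamma$ to simpler and simpler subsurfaces.

Fix a threshold $A>2\max\{A_0,E\}$. The next lemma detects a macroscopic distance in a single curve graph.

**Lemma 3.4.** *Suppose that $d(g,z)$ is macroscopic. Then there are a domain $Y$ and a number $m\to\infty$ with $m=o(R)$ such that the following hold. Here $k(x)$ denotes the Gromov product of $\pi_Y(x)$ and $\pi_Y(z)$, based at $\pi_Y(g)$.*

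- *(a) We have $k(z)>m$, and there is $c_1>0$ such that $\beta(x,z,y)\ge c_1R$ whenever $k(x),k(y)\le 2m/3$.*
- *(b) The sum of $\{d_W(g,z)\}_A$, over the domains $W\subsetneq Y$ with $d_Y(g,\partial W)\le3m$, is $o(R)$.*

*Proof.* Put $\delta_Y=\sum_{W\subseteq Y}\{d_W(g,z)\}_A$. By (C2), $\delta_S$ is macroscopic. Choose $Y$ of least complexity with $\delta_Y$ macroscopic. The maximum of $\delta_U$ over $U\subsetneq Y$ is then $\epsilon R$, where $\epsilon\to0$. Choose $m\to\infty$ so slowly that $m\epsilon\to0$ and $m/R\to0$.

Let $v_0,v_1,\dots$ be the vertices of $[g,z]_Y$. By (C3), each $W\subsetneq Y$ that contributes to $\delta_Y$ is nested in a component of $Y\smallsetminus v_j$ for some $j$, and then $d_Y(\partial W,v_j)\le E$. For each $j$ there are at most two such components. So the sum in (b) is at most $2(3m+E+1)\epsilon R$, which proves (b).

Now let $k(u)\le m$. The distance from $v_j$ to $[g,u]_Y$ is at least $j-m$. If a contributing $W\subsetneq Y$ is not counted in (b), its index $j$ exceeds $3m-E$. Thus (C3) gives $d_W(g,u)\le E$, and so $d_W(u,z)\ge d_W(g,z)/2$. Also $d_Y(u,z)\ge d_Y(g,z)-m$. Therefore
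$$\sum_W\{d_W(u,z)\}_{A/2}\ \ge\ \tfrac12\delta_Y-o(R).$$
By (C2) there is $c_1>0$ with $d(u,z)\ge c_1R$ for all such $u$. In particular $k(z)>m$.

Finally, if $k(x),k(y)\le2m/3$, then hyperbolicity and (C6) give $k(\mu(x,z,y))\le 2m/3+O(1)\le m$. This proves (a). ∎

**Lemma 3.5.** *Let $J$ be bad.*

1. *There is $c>0$ such that, for every fixed $N$, the interval $J$ contains $N$ disjoint intervals with $\beta\ge cR$. In particular $|J|/R\to\infty$.*
2. *The interval $J$ contains a bad interval on which $\varphi_\sigma\circ\gamma\le2R$, for some $\sigma\neq\emptyset$.*

*Proof.* Choose $s<u<t$ in $J$ such that $z=\gamma(u)$ is at macroscopic distance from $g=\mu(\gamma(s),z,\gamma(t))$. Take $Y,m,k$ from Lemma 3.4.

By (C6), $k(\gamma(s))$ and $k(\gamma(t))$ are $O(1)$. The function $k\circ\gamma$ is coarsely Lipschitz and $k(z)>m$. So there are $s'\in[s,u]$ and $t'\in[u,t]$ at which $k\circ\gamma=m/2+O(1)$, and such that $k\circ\gamma\le2m/3$ on $[s,s']$ and on $[t',t]$. Thus
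$$\beta(\gamma(s_1),z,\gamma(t_1))\ge c_1R\qquad\text{for all }s_1\in[s,s'],\ t_1\in[t',t].\tag{3.1}$$

Let $C=\mathcal T_{\partial Y}$ if $Y\ne S$, and let $C=\{g\}$ if $Y=S$.

**Claim.** *There is a constant $A_2$ with the following property. Let $H$ be a subinterval of $[s,s']$ or of $[t',t]$, and suppose that the values of $k\circ\gamma$ at its endpoints differ by at least $A_2$. Then*
$$\min_H d(\gamma,C)\le\beta(H)+o(R).$$

For $Y\ne S$ this follows from Lemma 3.2, since $|k(x)-k(y)|\le d_Y(x,y)$.

Let $Y=S$, and let $x,y$ be the endpoints of $\gamma|_H$, with $k(x)+A_2\le k(y)$. Let $v$ be the vertex of $[g,z]_S$ whose distance from $\pi_S(g)$ is nearest to $(k(x)+k(y))/2$. It is at least $A_2/2-1$ away from $[g,x]_S$ and from $[y,z]_S$. For large $A_2$ it is therefore within $O(1)$ of $[x,y]_S$. As in Lemma 3.2, some $z'\in\gamma(H)$ gives a point $e=\mu(x,z',y)$ with $d_S(e,v)=O(1)$. It suffices to prove that $d(g,e)=o(R)$.

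We have $d_S(g,e)\le m$. Suppose that $W\neq S$ and $d_W(g,e)>E$. Then $\partial W$ is close to $[g,e]_S$, so $d_S(g,\partial W)\le3m$. There are two cases.

- If $\partial W$ is more than $E$ away from $[e,z]_S$, then $d_W(e,z)\le E$.
- Otherwise $\partial W$ is within $O(1)$ of $v$. For large $A_2$, (C3) gives $d_W(g,x)\le E$ and $d_W(y,z)\le E$. Since $\pi_W(e)$ is close to $[x,y]_W$, it is close to $[g,z]_W$.

In both cases $d_W(g,e)\le d_W(g,z)+O(1)$. Now Lemma 3.4(b), together with (C2) for a larger threshold, gives $d(g,e)=o(R)$. This proves the claim.

By (3.1) and Lemma 3.3, there is $c>0$ such that $d(\gamma,C)\ge2cR$ throughout one of $[s,s']$ and $[t',t]$. Along that interval $k\circ\gamma$ changes by $m/2-O(1)\to\infty$. So it contains any fixed number of disjoint intervals $H$ to which the claim applies, and each has $\beta(H)\ge cR$. Since $\beta(H)=O(1+|H|)$, part (1) follows.

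Next apply the claim to $[s,s']$ and $[t',t]$ themselves. It gives $s_1\in[s,s']$ and $t_1\in[t',t]$ at which $d(\gamma,C)\le2R$. By convexity this bound holds on $[s_1,t_1]$, and this interval is bad by (3.1). If $C$ were a point, the interval would have length at most $4R$, contrary to (1). Hence $C=\mathcal T_{\partial Y}$, which proves (2). ∎

### 3.2. Completing the proof of Theorem 3.1

Let $\mathcal V$ be a possibly empty collection of disjoint proper domains. Write $W\prec\mathcal V$ if $W$ is nested in a member of $\mathcal V$. Call a pair $(J,\mathcal V)$ *admissible* if $J$ is bad and, for some fixed threshold $A'>\max\{A_0,E\}$,
$$\sup_{s,t\in J}\ \sum_{W\not\prec\mathcal V}\{d_W(\gamma(s),\gamma(t))\}_{A'}=O(R).$$

Admissible pairs exist. Indeed, take the interval from Lemma 3.5(2), and let $\mathcal V$ be the set of factors of $\sigma$. Each point of this part of $\gamma$ is within $2R$ of $\mathcal T_\sigma$, and on $\mathcal T_\sigma$ the projections to domains cut by $\sigma$ are coarsely constant. So (C2) gives the required bound.

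Choose an admissible pair for which $\sum_{V\in\mathcal V}\xi(V)$ is least. Then $\mathcal V\ne\emptyset$, because otherwise $|J|=O(R)$ by (C2), contrary to Lemma 3.5(1). Let $\sigma\neq\emptyset$ be the union of the boundaries of the members of $\mathcal V$.

Choose disjoint bad intervals $J_1<J_2<J_3$ in $J$. By Lemma 3.3 there is $b\in J_2$ such that $z=\gamma(b)$ has $\varphi_\sigma(z)$ macroscopic. Apply Lemma 3.4 to $z$ and $g=z_\sigma$, obtaining $Y,m,k$. Since $d_Y(g,z)>m$, property (C5) shows that $\sigma$ cuts $Y$. Consequently $d_Y(g,\sigma)\le E$.

Choose an interval $J'\subseteq J$ containing $b$ such that:

- $k\circ\gamma\ge m/2-O(1)$ on $J'$;
- each endpoint of $J'$ either is an endpoint of $J$ or has $k\circ\gamma\le m/2$.

*The interval $J'$ is bad.* If it shares an endpoint with $J$, it contains $J_1$ or $J_3$. If it does not, then Lemma 3.4(a) applies to its endpoints and $z$.

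For $s,t\in J'$, hyperbolicity shows that $[\gamma(s),\gamma(t)]_Y$ stays at least $m/2-O(1)$ away from $\pi_Y(\sigma)$. Suppose that $W\prec\mathcal V$ and that $W$ is not disjoint from $Y$. Since $\sigma$ cuts $Y$ but not $W$, the domain $Y$ is not nested in $W$. Hence $\partial W$ cuts $Y$. As $\partial W$ is disjoint from $\sigma$, (C1) and (C3) give
$$d_W(\gamma(s),\gamma(t))\le E\qquad(s,t\in J').$$

Let $\mathcal V'$ consist of the components of positive complexity of $V\smallsetminus Y$, for $V\in\mathcal V$, with boundaries in minimal position. Thus $W\prec\mathcal V'$ exactly when $W\prec\mathcal V$ and $W$ is disjoint from $Y$. The last inequality shows that $(J',\mathcal V')$ is admissible.

Since $\sigma$ cuts $Y$, some member of $\mathcal V$ is not disjoint from $Y$. So $\mathcal V'$ has strictly smaller total complexity than $\mathcal V$. This contradiction proves Theorem 3.1, and with it Theorem 1.4. ∎

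## 4. Bottlenecks and visibility

In this section we prove Theorem 1.1.

### 4.1. The structure of a ray

The existence of an unbounded projection, used in the next proof, is a known feature of hierarchy rays [DHS]. We include an argument.

**Proposition 4.1.** *Let $r$ be an infinite ray in $\mathcal T$. There are a possibly empty multicurve $\sigma$, factors $Y_1,\dots,Y_k$ of $\sigma$, rays $r_i$ in $\mathcal T(Y_i)$, and numbers $w_i>0$ with $\sum w_i^2=1$, with the following properties.*

- *The ray $r$ is asymptotic to a ray in $\mathcal T_\sigma$ whose $Y_i$-coordinate is $r_i(w_it)$ and whose other coordinates are constant.*
- *Each $\pi_{Y_i}(r(t))$ converges to a point $\lambda_i\in\partial\mathcal C(Y_i)$, and $\pi_W(r)$ is bounded for every other domain $W$.*

*Proof.* We first show that some projection of $r$ is unbounded. Suppose not. Fix a large threshold, and call $W$ *active* if $\operatorname{diam}\pi_W(r)$ exceeds it. By (C2) there are infinitely many active domains. By Theorem 1.4, each satisfies $d_W(r(0),r(t))>E$ for all large $t$.

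Choose $Y$ of least complexity containing infinitely many active domains. Choose active domains $W_1,W_2,\ldots\subsetneq Y$ so that none lies in a proper subsurface of $Y$ filled by some of its predecessors. This is possible because at each stage there are finitely many such subsurfaces, and each contains finitely many active domains.

The subsurface filled by a set of the $W_l$ now gains complexity with each new member, until it equals $Y$. Hence each curve of $Y$ fails to cut at most $\xi(Y)$ of them. But for any $N$ and all large $t$, each of $W_1,\dots,W_N$ is missed by a vertex of $[r(0),r(t)]_Y$, by (C3). This geodesic has bounded length, which is a contradiction for large $N$.

Suppose that $\pi_S(r)$ is unbounded. By Theorem 1.4 it converges to a point of $\partial\mathcal C(S)$, and by (C3) every other projection is bounded. We take $\sigma=\emptyset$.

Otherwise $\pi_Y(r)$ is unbounded for some $Y\neq S$. By Theorem 1.4, $\varphi_{\partial Y}(r(t))\le D$ at arbitrarily large times. By convexity $\varphi_{\partial Y}$ is bounded on $r$, so $r$ is asymptotic to a ray in $\mathcal T_{\partial Y}$. Each coordinate of that ray is constant or is a ray traversed at constant speed. The proposition follows by induction on complexity. ∎

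The product form gives the uniform bound
$$\sup\{\operatorname{diam}\pi_W(r):\ W\text{ is not nested in any support}\}<\infty.\tag{4.1}$$
Consequently, if a multicurve $\tau$ cuts no support, then $\varphi_\tau$ is bounded on $r$ in terms of $r$ and $\varphi_\tau(r(0))$.

If the ending lamination of $r$ in the sense of [BMM1] is minimal and filling, then by [K] the only support is $S$, and $\lambda_1$ is that lamination.

### 4.2. Visibility and the necessary conditions

**(1) implies (2).** We argue as in [BMM1]. Choose points of $\overline{r(n)r'(n)}$ in the compact set, and pass to a subsequence on which they converge. By CAT(0) geometry the segments converge to a line asymptotic to the two rays. The line meets $\mathrm{Teich}(S)$, so by non-refraction it lies there.

**(2) implies (1).** Let $\zeta$ be the line, and let $s_n,t_n\to\infty$. The segments $\overline{r(s_n)r'(t_n)}$ stay a bounded distance from $\zeta$, so their ultralimit is a line parallel to $\zeta$. By Lemma 2.1 it equals $\zeta$. Since the sequences were arbitrary, a small closed ball about $\zeta(0)$ satisfies (1).

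**(2) implies (3).** If a curve $\alpha$ cuts no support of either ray, then $\varphi_\alpha$ is bounded on $\zeta$. Lemma 2.1 gives $\zeta\subset\mathcal T_\alpha$, which is absurd. This proves (a).

Given (a), equality of the laminations forces both rays to have the single support $S$. Then $\pi_S(\zeta(t))$ and $\pi_S(\zeta(-t))$ converge to the same boundary point. So $[\zeta(-t),\zeta(t)]_S$ recedes from $\pi_S(\zeta(0))$, contrary to Theorem 1.4. This proves (b).

For (c), define $\theta,\theta'\in[0,\pi/2)$ by $\cos^2\theta=\sum_Iw_i^2$ and $\cos^2\theta'=\sum_Jw_j'^2$. If (c) fails for $I,J$, then $\theta+\theta'\le\pi/2$.

Let $e_0,e_3$ be the endpoints at infinity of $r,r'$. Let $e_1$ be the endpoint of the product ray obtained from that of $r$ by keeping only the moving coordinates in $I$. Define $e_2$ from $r'$ and $J$ in the same way. The Tits angles satisfy
$$\angle(e_0,e_1)\le\theta,\qquad\angle(e_1,e_2)=\pi/2,\qquad\angle(e_2,e_3)\le\theta'.$$
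The equality holds because $e_1$ and $e_2$ are represented by rays in different factors of a single stratum closure.

At $x=\zeta(0)$ we have $\angle_x(e_0,e_3)=\pi$, and angles at $x$ are at most Tits angles. The triangle inequality therefore forces $\angle_x(e_1,e_2)=\angle(e_1,e_2)=\pi/2$. So there is a flat sector with vertex $x$ [BH, II.9.9], which contradicts negative curvature. ∎

### 4.3. Sufficiency

Assume (3). We prove (2). Both conditions depend only on asymptote classes, so we may assume that $r(0)=r'(0)=o\in\mathrm{Teich}(S)$. By non-refraction, the rays and the segments $\gamma_n=\overline{r(n)r'(n)}$ lie in $\mathrm{Teich}(S)$. In this subsection $O(1)$ may depend on $r,r'$, but not on $n$.

**Lemma 4.2.** *The distance $d(o,\gamma_n)$ is bounded.*

*Proof.* Parametrize $\gamma=\gamma_n$ by $[0,L]$, starting at $r(n)$. Note that $L\le2n$. Let $h_i(z)$ be the Gromov product of $\pi_{Y_i}(z)$ and $\lambda_i$, based at $\pi_{Y_i}(o)$. Define $h'_j$ in the same way. By Theorem 1.4, each of these functions is monotone along $\gamma$ up to a bounded error.

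*Step 1. There is $M$ such that if $h_i(z)\ge M$ and $h'_j(z)\ge M$, then $Y_i$ and $Y'_j$ are disjoint.*

If $Y_i=Y'_j$, then both equal $S$ by (a), and the assertion follows from (b) and hyperbolicity. If the domains are neither equal nor disjoint, we may assume that $\partial Y_i$ cuts $Y'_j$. Points with large $h'_j$ are joined in $\mathcal C(Y'_j)$ by geodesics far from $\partial Y_i$. By (C3) they project to a bounded subset of $\mathcal C(Y_i)$, so $h_i$ is bounded on them. This proves Step 1.

By (a), no $Y_i$ is disjoint from all the $Y'_j$. So for large $n$ we have $h_i(r'(n))<M$, while $h_i(r(n))\to\infty$. The symmetric statements hold for $h'_j$. After enlarging $M$, we can therefore choose $t_i,t'_j\in(0,L)$ such that
$$h_i\circ\gamma\ge M\text{ on }[0,t_i],\qquad h_i\circ\gamma\le3M\text{ on }[t_i,L],$$
$$h'_j\circ\gamma\le3M\text{ on }[0,t'_j],\qquad h'_j\circ\gamma\ge M\text{ on }[t'_j,L].$$

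*Step 2. There is $K$ such that if $z\in\gamma$ and $d_W(o,z)>K$, then $W$ is nested in some $Y_i$ with $h_i(z)>3M$, or in some $Y'_j$ with $h'_j(z)>3M$.*

By Theorem 1.4, $\pi_W(z)$ is close to $[o,r(n)]_W$ or to $[o,r'(n)]_W$; say the former. For large $K$, (4.1) shows that $W$ is nested in some $Y_i$. If $W=Y_i$, then $h_i(z)\ge K-O(1)$.

Suppose that $W\subsetneq Y_i$ and $h_i(z)\le3M$. By (C3), $\partial W$ is close to both $[o,z]_{Y_i}$ and $[o,r(n)]_{Y_i}$. Hence $d_{Y_i}(o,\partial W)\le3M+O(1)$. For a large fixed $T$ and all $n\ge T$, (C3) then gives $d_W(r(T),r(n))\le E$. So
$$d_W(o,z)\le d_W(o,r(T))+O(1),$$
which is bounded independently of $W$ and $n$. This proves Step 2.

*Step 3.* Put $a_i(t)=d(p_{Y_i}(o),p_{Y_i}(\gamma(t)))$, and define $a'_j$ in the same way. By Proposition 4.1,
$$a_i(0)=w_in+O(1),\qquad a'_j(L)=w'_jn+O(1).$$
By Steps 1 and 2, no $W\subseteq Y_i$ has $d_W(o,\gamma(t_i))>K$. Hence $a_i(t_i)=O(1)$, and likewise $a'_j(t'_j)=O(1)$.

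The points $t_i,t'_j$ divide $[0,L]$ into boundedly many intervals. For one of them, $[u,v]$, let $I=\{i:t_i\ge v\}$ and $J=\{j:t'_j\le u\}$. By Step 1, the domains indexed by $I$ and $J$ are pairwise disjoint. By Step 2, (C5) and (C2), the segment $\gamma([u,v])$ stays within $O(1)$ of a convex product
$$\prod_{i\in I}\mathcal T(Y_i)\times\prod_{j\in J}\mathcal T(Y'_j)\times\{\text{point}\}\ \subset\ \mathcal T,$$
which is at bounded distance from $o$.

Put $\kappa=(\sum_Iw_i^2+\sum_Jw_j'^2)^{1/2}$. The Cauchy–Schwarz inequality in this product gives
$$\sum_{i\in I}w_i\big(a_i(u)-a_i(v)\big)+\sum_{j\in J}w'_j\big(a'_j(v)-a'_j(u)\big)\le\kappa\,(v-u)+O(1).$$
Sum over all the intervals. The left side telescopes to $2n+O(1)$, which is at least $L-O(1)$. Therefore
$$\sum_{[u,v]}(1-\kappa)(v-u)\le O(1).$$

On the first and last intervals $\kappa=1$. On every other interval $\kappa<1$, by (c) and the positivity of the speeds. As $\kappa$ has finitely many possible values, all the $t_i$ and $t'_j$ are within $O(1)$ of one another. At the first of them, $\gamma$ is close to $\prod_i\mathcal T(Y_i)\times\{\text{point}\}$ and every $a_i$ is bounded. So it is a bounded distance from $o$. ∎

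Reparametrize so that $d(o,\gamma_n(0))$ is bounded. By CAT(0) comparison there is $K_1$ such that $\gamma_n(-t)$ is within $K_1$ of $r(t)$, and $\gamma_n(t)$ is within $K_1$ of $r'(t)$, for $0\le t\le n-K_1$.

We show that every sequence of curves $\alpha_n$ is anchored at $0$. If $\varphi_{\alpha_n}(o)\to\infty$, this follows from (L1) applied to $\overline{o\,\gamma_n(0)}$. So assume that $\varphi_{\alpha_n}(o)$ is bounded.

If $\alpha_n$ cuts no $Y_i$, it lingers on the left by (4.1). If it cuts some $Y_i$, then $\pi_{Y_i}(\mathcal T_{\alpha_n})$ lies in a fixed bounded set. Hence $\varphi_{\alpha_n}(r(T))\ge K_1+1$ for some fixed $T>0$. Applying (L1) to $\overline{r(T)\gamma_n(-T)}$ shows that $\alpha_n$ is anchored at $-T$. The same alternative holds on the right.

By (a), $\alpha_n$ is anchored on at least one side. On the other side it is anchored or lingers. By Lemma 2.2(2) and (3), it does not pinch between the first anchor and $0$. By Lemma 2.2(1), it is anchored at $0$.

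Lemma 2.2(4) now places $\gamma_n(0)$ in a compact subset of $\mathrm{Teich}(S)$. The limiting argument of §4.2 gives the line required in (2). This completes the proof of Theorem 1.1. ∎

### 4.4. The co-large case

Let $\omega=\partial X$ be co-large, and let $r$ be strongly asymptotic to a thick part of $\mathcal S(\omega)=\mathrm{Teich}(X)$. The supports of $r$ are nested in $X$.

If $X$ is not itself the support, some curve $\alpha$ of $X$ cuts no support. Then $r$ stays a bounded distance from $\mathcal T_{\omega\cup\alpha}$. Apply Lemma 2.1 to the surface $X$ and the ultralimit of the rays $t\mapsto r(n+t)$. It gives $\varphi_\alpha(r(n))\to0$, contrary to thickness. So the only support is $X$.

The only curves that do not cut $X$ are the components of $\omega$, and no domain is disjoint from $X$. Thus two such rays satisfy (a)–(c) whenever their multicurves have no common component. This includes the filling case, which is Theorem 1.2 of [MiM].

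## 5. Bottlenecks for strata

Write $\mathcal D,\mathcal A,\mathcal B$ for the sets attached to $\omega$, and $\mathcal D',\mathcal A',\mathcal B'$ for those attached to $\omega'$.

### 5.1. Bounded sets

*Proof of Theorem 1.3(1).* Suppose that $Y\in\mathcal D$ and $Y'\in\mathcal D'$ are equal or disjoint. Let $f,f'$ be partial pseudo-Anosov maps supported on them, with $f=f'$ if $Y=Y'$. Fix $p\in\mathcal S(\omega)$, $q\in\mathcal S(\omega')$ and $x\in\mathcal T_{\partial Y\cup\partial Y'}$.

The segment from $f^np\in\mathcal S(\omega)$ to $f'^nq\in\mathcal S(\omega')$ stays a bounded distance from the segment joining $f^nx$ to $f'^nx$. If $Y=Y'$, the latter is a single point tending to infinity. Otherwise it joins $(f^nx_Y,x_{Y'})$ to $(x_Y,f'^nx_{Y'})$ in a product $\mathcal T(Y)\times\mathcal T(Y')$. At each of its points one coordinate is at least halfway out, so its distance from $x$ tends to infinity. Thus no bounded set blocks $\omega$ and $\omega'$.

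Conversely, assume the condition. Then $\mathcal D\cap\mathcal D'=\emptyset$, and every domain of $\mathcal D$ overlaps every domain of $\mathcal D'$. On a segment $\overline{pq}$ between the strata, choose $z$ with $\varphi_\omega(z)=\varphi_{\omega'}(z)$.

Suppose that this common value is large. Then there is a domain $W$ cut by $\omega$ with $d_W(z,\omega)$ large, and a domain $W'$ cut by $\omega'$ with $d_{W'}(z,\omega')$ large. If $\omega'$ also cut $W$, then Theorem 1.4 would bound $d_W(z,\omega)$ in terms of the fixed pair $\omega,\omega'$. So $W\in\mathcal D'$, and likewise $W'\in\mathcal D$.

These two domains overlap. Also $\partial W'$ is disjoint from $\omega$, and $\partial W$ is disjoint from $\omega'$. So $d_W(z,\partial W')$ and $d_{W'}(z,\partial W)$ are both large, contrary to (C4).

Hence $\varphi_\omega(z)=\varphi_{\omega'}(z)$ is bounded. Every domain is cut by $\omega$ or $\omega'$, so (C2) bounds $d(o,z)$. ∎

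*Proof of Theorem 1.2.* Let $\xi(S)\ge4$. Then $S$ contains disjoint domains $Y,Y'$, each a one-holed torus or a disk with three punctures, with distinct boundary curves $\tau,\tau'$. Their complements $Z=S\smallsetminus Y$ and $Z'=S\smallsetminus Y'$ are overlapping domains.

Choose curves $\omega\subset Z$ and $\omega'\subset Z'$ with $d_Z(\omega,\tau')$ and $d_{Z'}(\omega',\tau)$ large. Then $Y\in\mathcal D$ and $Y'\in\mathcal D'$. By Theorem 1.3(1), no bounded set blocks $\omega$ and $\omega'$.

To see that they fill, suppose that a curve $\alpha$ is disjoint from both. If $\alpha$ does not cut $Z$, then it equals $\tau$ or lies in $Y$. In that case $d_{Z'}(\alpha,\tau)\le1$, so $\alpha$ crosses $\omega'$. Hence $\alpha$ cuts $Z$, and similarly it cuts $Z'$. But then $d_Z(\alpha,\tau')$ and $d_{Z'}(\alpha,\tau)$ are both large, contrary to (C4).

If $\xi(S)\le3$, any two disjoint domains are the two sides of a single curve. So if the condition of Theorem 1.3(1) fails, there is a curve disjoint from both $\omega$ and $\omega'$, and they do not fill. ∎

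### 5.2. Thick and compact sets

*Necessity in Theorem 1.3(2).* Let $\alpha\in\mathcal B\cap\mathcal B'$. If $\alpha$ does not cross $\omega$, choose $p_n\in\mathcal S(\omega)$ converging to a point of $\mathcal T_{\omega\cup\alpha}$. Otherwise put $p_n=f^np$, where $p\in\mathcal S(\omega)$ and $f$ is a partial pseudo-Anosov map on a domain of $\mathcal D$ not cut by $\alpha$. In the second case $p_n$ tends to infinity and $\varphi_\alpha(p_n)$ is constant. Choose $q_n\in\mathcal S(\omega')$ in the same way.

Suppose that $\overline{p_nq_n}$ meets a fixed bounded subset of a thick part, at a point $x_n$. Lemma 2.1 then gives $\varphi_\alpha(x_n)\to0$, a contradiction. ∎

*Sufficiency in Theorem 1.3(2) and (3).* Assume that $\mathcal B\cap\mathcal B'=\emptyset$. Then $\omega$ crosses $\omega'$. The condition of part (1) also holds, since otherwise a boundary curve of one of the two domains would lie in $\mathcal B\cap\mathcal B'$.

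Let $\gamma_n:[-l_n,l'_n]\to\mathcal T$ be any sequence of segments from $\mathcal S(\omega)$ to $\mathcal S(\omega')$. Their interiors lie in $\mathrm{Teich}(S)$. Let $\gamma_n(0)$ be a point where $\varphi_\omega=\varphi_{\omega'}$. By the proof of part (1), this value is at most a constant $K$, and $d(o,\gamma_n(0))$ is bounded. By convexity, $\varphi_\omega\le K$ at negative parameters and $\varphi_{\omega'}\le K$ at positive ones. Also $l_n,l'_n\ge c_0/2$.

Fix $\eta<\min\{1,c_0/4\}$ so small that, within distance $\eta$ of any $\mathcal T_\sigma$, the Bers pants decompositions contain $\sigma$. We consider only times in $[-l_n+\eta,\,l'_n-\eta]$. Each step below has a symmetric version, with the two multicurves and the two directions exchanged.

*Step 1. Let $\alpha_n$ cross $\omega$, and let $t_n$ be a time. Then $\alpha_n$ is anchored at some time $s_n\le t_n$, or it lingers on the left. If it lingers on the left, then $\alpha_n\in\mathcal B$.*

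If $l_n$ is bounded, then $\alpha_n$ is anchored at $-l_n+\eta$, because the Bers marking there contains $\omega$. So let $l_n\to\infty$.

Suppose that $\varphi_{\alpha_n}(\gamma_n(s_n))\ge K+2$ at some time $s_n\le\min\{t_n,0\}$. Join $\gamma_n(s_n)$, by a segment of length at most $K+1$, to a point of $\mathrm{Teich}(S)$ within $\eta$ of $\mathcal T_\omega$. By (L1), $\alpha_n$ is anchored at $s_n$.

If there is no such time, then $\alpha_n$ lingers on the left. In that case there are points arbitrarily far apart that are a bounded distance from both $\mathcal T_\omega$ and $\mathcal T_{\alpha_n}$. By (C1) and (C2), some domain is cut by neither $\omega$ nor $\alpha_n$. So $\alpha_n\in\mathcal B$.

*Step 2. If $\alpha_n\notin\mathcal B$ pinches at $t_n$, then $\alpha_n\in\mathcal A'$.*

By Step 1, $\alpha_n$ is anchored at a time $s_n\le t_n$. If it crosses $\omega'$, then it is also anchored at a time after $t_n$, or it lingers on the right. Both possibilities contradict Lemma 2.2. If it is a component of $\omega'$, then convexity gives $\varphi_{\alpha_n}\to0$ on $[t_n,t_n+\eta/2]$, contrary to (L3). This proves Step 2.

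Every curve lies outside $\mathcal B$ or outside $\mathcal B'$. So every pinching curve lies in $\mathcal A\cup\mathcal A'$ and is anchored at some time. Let $P\subset\mathbb R$ be the set of limits of times at which a curve of $\mathcal A$ pinches. Define $P'$ from $\mathcal A'$ in the same way.

By Lemma 2.2(3), distinct points of $P\cup P'$ come from distinct curves. Points less than $c_0$ apart come from disjoint curves. Hence $P\cup P'$ is locally finite.

Choose $t\notin P\cup P'$ with $|t|<c_0/4$. The points $\gamma_n(t)$ lie in a fixed bounded subset of a thick part. Since the sequence $\gamma_n$ was arbitrary, this proves (2).

Now assume also that every curve of $\mathcal A$ crosses every curve of $\mathcal A'$.

*Step 3. The set $P$ is bounded above, the set $P'$ is bounded below, and every point of $P$ is less than every point of $P'$.*

Let $\alpha_n\in\mathcal A$ pinch at $t_n\ge0$. Then $\gamma_n(t_n)$ is within $K$ of $\mathcal T_{\omega'}$ and within $1$ of $\mathcal T_{\alpha_n}$. A domain not cut by $\omega'$ is cut by both $\alpha_n$ and $\omega$, and these are disjoint. So all the coefficients $d_W(o,\gamma_n(t_n))$ have a bound that depends only on $K,o,\omega,\omega'$. This bounds $P$ above, and $P'$ is treated symmetrically.

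Next suppose that $\alpha_n\in\mathcal A$ pinches at $t_n$ and $\alpha'_n\in\mathcal A'$ pinches at $t'_n$, with $\lim t'_n\le\lim t_n$. The curves cross, so the limits differ by at least $c_0$. Since $\alpha'_n\notin\mathcal B$, it is anchored at a time before $t'_n$.

It is also anchored at $t_n$. Indeed, the Bers marking there contains $\alpha_n$, which is disjoint from $\omega$, and both $\alpha_n$ and $\omega$ cross $\alpha'_n$. This contradicts Lemma 2.2(2) and proves Step 3.

Curves of $\mathcal A$ cross $\omega'$, so $P$ stays at least $c_0$ from the right end of the limiting parameter interval. Likewise $P'$ stays at least $c_0$ from the left end. We can therefore choose a constant time $t$ strictly above $P$ and strictly below $P'$.

Let $\alpha_n$ be any sequence of curves. By symmetry we may assume that $\alpha_n\notin\mathcal B$. By Step 1 it is anchored at a time $s_n\le t$. By Step 2 and the choice of $t$, it does not pinch on $[s_n,t]$. So it is anchored at $t$.

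By Lemma 2.2(4), the points $\gamma_n(t)$ lie in a compact subset of $\mathrm{Teich}(S)$. Since the sequence $\gamma_n$ was arbitrary, this proves (3). ∎

Every curve of $\mathcal B$ is within distance $2$ of every component of $\omega$, and every curve of $\mathcal A$ is within distance $1$. This gives the assertions about distances $4$ and $5$ in the introduction.

### 5.3. Examples

Let $\xi(S)\geq4$.

**Example 5.1 (The speeds matter).** Use the notation of the proof of Theorem 1.2. Put $Y_1=Y$ and $Y'_1=Y'$. Choose $\omega$ to be a boundary curve of a domain $Y_2\subsetneq Z$, and $\omega'$ to be a boundary curve of a domain $Y'_2\subsetneq Z'$.

Among the four pairs $(Y_i,Y'_j)$, only $(Y_1,Y'_1)$ is disjoint. Every curve cuts $Y_2$ or $Y'_2$.

Let $r$ and $r'$ be products of pseudo-Anosov axes [DW], with supports $Y_1,Y_2$ and $Y'_1,Y'_2$. These rays lie in thick parts of the strata of two filling multicurves. By Theorem 1.1, they are joined by a line in $\mathrm{Teich}(S)$ exactly when $w_1^2+w_1'^2<1$.

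**Example 5.2 (Distance 4).** Keep $Y,\tau,Z$ as above. Choose a curve $\alpha\subset Z$ with a single factor $U$. Now let $Y',\tau',Z'$ be the images of $Y,\tau,Z$ under a high power of a pseudo-Anosov map of $U$. Then every curve in $Y\cup\tau$ crosses every curve in $Y'\cup\tau'$.

Choose curves $\omega\subset Z$ and $\omega'\subset Z'$ far from $\alpha$ in $\mathcal C(Z)$ and $\mathcal C(Z')$ respectively. Then $\alpha\in\mathcal B\cap\mathcal B'$, so no compact subset of $\mathrm{Teich}(S)$ blocks $\omega$ and $\omega'$.

The path $\omega,\tau,\alpha,\tau',\omega'$ has length $4$. The curves $\alpha,\tau',\omega'$ all cut $Z$, so $d_Z(\omega,\omega')$ is large. A path of length at most $3$ from $\omega$ to $\omega'$ would therefore have an interior vertex in $Y\cup\tau$. Similarly it would have one in $Y'\cup\tau'$. These two vertices cross, which is impossible on such a path. So the distance is exactly $4$.
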